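\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\tr}{\operatorname{tr}}

\title[Smooth dependence of cylindrical blowups]{Uniqueness and Smooth Dependence of Cylindrical Blowups for Forced Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hirsch and Zhu showed that a forced mean curvature flow has only one blowup at a multiplicity one cylindrical singularity. We show that this blowup is a $C^\infty$ function of the singular point. Moreover, all nearby points of at least the same density lie on a single $C^\infty$ submanifold, whose tangent planes at these points are the axes of the blowups. The results hold in every dimension and codimension, and in Riemannian manifolds. Even for hypersurfaces without forcing, the known regularity was $C^{2,\alpha}$, after removing a lower-dimensional set.
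\end{abstract}

\maketitle

\section{Introduction}

When blowups of a geometric flow are unique, they define a map from singular points to singularity models. Uniqueness says that this map exists, and what one can learn about the singular set depends on how regular the map is. In this paper we determine its regularity at cylindrical singularities.

A \emph{mean curvature flow with forcing} (MCFf) is a family $M^n_s$ of submanifolds of an open subset of $\R^N$ with normal velocity
\[
\mathbf H+\mathbf F^\perp .
\]
We let $\mathbf F$ be any smooth function of position, time and tangent plane. By isometric embedding, this covers mean curvature flow (MCF) in Riemannian manifolds. The flow may be smooth and properly embedded up to a first singular time or, more generally, a unit-regular integral Brakke flow. We write $\Theta(q)$ for the Gaussian density at a spacetime point $q$, and we consider tangent flows for negative times.

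Hirsch and Zhu \cite[Theorem 1.1]{HZ}, extending the work of Colding--Minicozzi \cite{CM15,CM19}, proved that a multiplicity one cylindrical tangent flow of a smooth MCFf is unique. Under the same hypothesis on the tangent flow we obtain the following.

\begin{theorem}\label{thm:main}
Suppose that one tangent flow of a MCFf at $p$ is a multiplicity one cylinder $\mathbb S^{n-k}\times\R^k$, where $1\le k\le n-1$. Then $p$ has a spacetime neighbourhood $\mathcal O$ such that the set $Z=\{q\in\mathcal O:\Theta(q)\ge\Theta(p)\}$ has the following properties.
\begin{enumerate}
\item At each $q\in Z$ the tangent flow is unique. It is a multiplicity one cylinder $\Gamma_q$ with a $k$-dimensional axis $Y_q$.
\item $Z$ is contained in a $k$-dimensional embedded $C^\infty$ submanifold $S\subset\R^N\times\R$ with $T_qS=Y_q\times\{0\}$ for every $q\in Z$.
\item The map $q\mapsto\Gamma_q$ extends to a $C^\infty$ map from $S$ to the manifold of cylinders.
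\end{enumerate}
\end{theorem}

No convexity or nondegeneracy is assumed, and no exceptional set is removed from $Z$. Part (1) is in essence the theorem of \cite{HZ}. We reprove it because we need stronger estimates, namely those of Proposition \ref{prop:unique}. Parts (2) and (3) are the new results.

The regularity cannot be improved to real analyticity. To see this, take the shrinking cylinder in $\R^{n+1}$ and embed $\R^{n+1}$ isometrically in $\R^{n+2}$, bending one axis direction along a smooth curve that is not analytic. This gives a MCFf whose singular set is a smooth, non-analytic $k$-manifold.

Covering by the neighbourhoods $\mathcal O$ and using invariance of domain, we deduce:

\begin{corollary}
Let $Z_k$ be the set of points at which a MCFf has a multiplicity one tangent flow $\mathbb S^{n-k}\times\R^k$. Every compact subset of $Z_k$ lies in finitely many $C^\infty$ submanifolds of dimension $k$. Every subset of $Z_k$ that is a connected topological $k$-manifold is a $C^\infty$ submanifold of a single time slice.
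\end{corollary}

The theorem does not treat cylinders of higher multiplicity, and it does not assert that singular points of density less than $\Theta(p)$ lie on $S$.

\subsection{Background and history}

Uniqueness of multiplicity one tangent flows was proved by Schulze \cite{Sch} for closed shrinkers, by Colding--Minicozzi \cite{CM15,CM19} for round cylinders, by Zhu \cite{Zhu} for a larger class of cylinders, and by Chodosh--Schulze \cite{CS} for asymptotically conical shrinkers. The preprint \cite{OAI} treats all tangent flows at the first singular time of a closed embedded surface in $\R^3$. Bamler--Lai \cite{BL} gave another proof for round cylinders, and Ghosh \cite{Gho} treated flows with free boundary. These theorems concern the blowup at one point.

The dependence on the point was first studied by Colding--Minicozzi \cite{CM16}. The {\L}ojasiewicz inequalities of \cite{CM15}, like those of \cite{HZ}, control the axis at scale $r$ up to a negative power of $|\log r|$, and in \cite{CM16} this is used to place the cylindrical singular set in Lipschitz submanifolds. The strongest earlier result that we know of is due to Sun--Wang--Xue \cite{SWX}. For unforced flows of hypersurfaces in Euclidean space, they show that $Z_k$ is locally contained in a $C^{2,\alpha}$ submanifold once lower-dimensional parts are removed. Related regularity theorems are those of Zaag \cite{Zaag} for the semilinear heat equation and of Figalli--Ros-Oton--Serra \cite{FRS} for the Stefan problem.

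\subsection{Proof strategy}

At a neckpinch the rescaled flow approaches the cylinder only at the rate $1/t$, where $t=-2\log r$. So there is no expansion in powers of $r$ from which to read off derivatives of $\Gamma_q$. Furthermore, points with fast and slow convergence may accumulate at one another.

We therefore regard $Z$ as the set of centres for which the rescaled flow lies on the centre-stable manifold of the cylinder. We do not construct this manifold, since the flow is uncontrolled far from the centre. We only construct the Taylor series of its defining function at each point of $Z$, by the Lyapunov--Perron method, linearising along the actual flow. We then check that these series satisfy the hypothesis of Whitney's extension theorem.

Two estimates make this possible. First, the rescaled flow is a graph out to a radius $R(t)$ with $R(t)^2/t\to\infty$. Cutoff errors then decay faster than any exponential in Gaussian norms, even after differentiating them with respect to the centre. Second, the flow becomes rotationally symmetric exponentially fast. This separates the rotations of the cylinder from the slowly decaying modes.

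The proofs of these two estimates use known ideas. For unforced flows, the Riccati equation for the slow modes and large graphical radii appear in Sun--Xue \cite{SX} and in \cite{SWX}. The combination of pseudolocality with a finite-dimensional differential inequality is used in \cite{CM15,BL}. Adjusting the axis at each scale goes back to Allard--Almgren \cite{AA}, and our use of it is close to the neck improvement theorem of Brendle--Choi \cite{BC}.

\subsection*{Overview of the paper}

Section \ref{s:prelim} sets up the graph equation and states two linear estimates, whose proofs are in Appendix \ref{s:app}. Section \ref{s:ext} contains the extension step, and Section \ref{s:unique} proves part (1) of Theorem \ref{thm:main}. Section \ref{s:smooth} proves parts (2) and (3).

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Put $j=n-k$, $\varrho=\sqrt{2j}$ and $\gamma=1/(8j)$. Write points of $\R^N$ as $X=(x,y,z)\in\R^{j+1}\times\R^k\times\R^{N-n-1}$, and let
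\[
\Gamma=\{|x|=\varrho,\ z=0\},\qquad Q_R=\{|y|<R,\ |x|^2+|z|^2<R^2\},\qquad \yy=1+|y|.
\]
The \emph{graph} of $u=(u^0,u'):\Gamma\to\R\times\R^{N-n-1}$ consists of the points $((\varrho+u^0)\theta,y,u')$, where $\theta=x/|x|$. A flow is a \emph{graph in $Q_R$} at a given time if it is smooth with multiplicity one there and its intersection with $Q_R$ is a graph over $\Gamma\cap\{|y|<R\}$. We use $\nabla$ for derivatives on $\Gamma$ and $D$ for derivatives in space and time. The space $L^2$ carries the weight $e^{-|y|^2/4}$. We fix a smooth function $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The group $G=O(j+1)\times O(N-n-1)$ acts on graphs, and hence on functions $u$. Let $\bar u$ be the $G$-average of $u$ and let $\tilde u=u-\bar u$. We call $u$ \emph{symmetric} if $\tilde u=0$, and of \emph{mean zero} if $\bar u=0$. Let $\fm\subset\mathfrak{so}(N)$ be the orthogonal complement of the Lie algebra of the stabiliser of $\Gamma$.

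\subsection{Forced flows and rescaling}

Given a centre $q=(X_0,s_0)$ and a \emph{frame} $g\in O(N)$, the rescaled flow is
\begin{equation}\label{eq:rescale}
\Sigma_t=e^{t/2}g^{-1}\big(M_{s_0-e^{-t}}-X_0\big).
\end{equation}
Its normal velocity is $\mathbf H+\frac12X^\perp+e^{-t/2}\mathbf G^\perp$, where $\mathbf G$ is $\mathbf F$ written in the new coordinates. We only use regions with $|X|\ll e^{t/2}$. There all derivatives of $\mathbf G$ are bounded, including those with respect to $q$ and $g$.

Recall that a Brakke flow is unit-regular if it is smooth near every point of density one. We use three standard facts.
\begin{itemize}
\item[(F1)] Localised Gaussian ratios are almost monotone \cite[\S\S10--11]{Wh97}. Thus area ratios are locally bounded and $\Theta$ is upper semicontinuous. If $q_i\to p$ and $\Theta(q_i)\ge\Theta(p)$, then every limit of blowups centred at $q_i$ is self-similar for negative times.
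\item[(F2)] Blowups of flows with uniform bounds on $\mathbf F$ and on the area ratios subconverge to an unforced unit-regular integral Brakke flow. The supports converge locally, and the convergence is smooth wherever the limit is smooth with multiplicity one \cite{Wh97,Wh05,SW}.
\item[(F3)] If such a limit is smooth up to and including a time at which it is a round cylinder, then it continues as the shrinking cylinder. This follows from pseudolocality and uniqueness for flows of bounded curvature \cite{INS,CY}.
\end{itemize}
All constants may depend on $n$, $N$, and the bounds for $\mathbf F$ and the area ratios.

\subsection{The graph equation}

For a graph with $u^0\ge-\frac14$, the rescaled flow is a system
\begin{equation}\label{eq:graph}
u_t=a^{il}(u,\nabla u)\nabla_{il}u-\tfrac12y\cdot\nabla_yu+B(u,\nabla u)+e^{-t/2}\mathcal G=:Lu+\cN(u).
\end{equation}
Here $a\le2$ is the inverse of the induced metric, so the principal part is the same scalar operator on each component. The functions $a$ and $B$ are rational and $G$-equivariant, and $B(0,0)=0$. The forcing term $\mathcal G$ is a smooth function of $(q,g,t,\theta,y,u,\nabla u)$, with all derivatives bounded when $u$ and $\nabla u$ are bounded. The linearisation of the unforced equation at $u=0$ is
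\[
Lu=\Delta_\Gamma u-\tfrac12y\cdot\nabla_yu+(u^0,\tfrac12u').
\]
For symmetric $u$ the radius $r=\varrho+u^0$ satisfies, without forcing,
\[
r_t=\Delta_yr-\frac{\nabla^2r(\nabla r,\nabla r)}{1+|\nabla r|^2}-\frac12y\cdot\nabla_yr-\frac jr+\frac r2 .
\]
So on symmetric functions the quadratic part of $\cN$ is $-(u^0)^2/(2\varrho)$.

Products of spherical harmonics of degree $l$ and Hermite polynomials of degree $m$ diagonalise $L$. The eigenvalues are $c-\frac{l(l+j-1)}{2j}-\frac m2$, with $c=1$ for $u^0$ and $c=\frac12$ for $u'$. Hence:
\begin{itemize}
\item On symmetric functions the eigenvalues are $1,\frac12,0,-\frac12,\dots$, and the first is simple. The kernel consists of the functions $u^0=P_b(y):=\langle by,y\rangle-2\tr b$, with $b$ a symmetric $k\times k$ matrix. The projection of $P_b^2$ to the kernel is $8P_{b^2}$.
\item On mean zero functions the eigenvalues are $\frac12$, $0$, and numbers at most $-4\gamma$. The first eigenspace has dimension $N-k$ and comes from translations. The kernel comes from rotations and is isomorphic to $\fm$. We call the projection to it the \emph{rotation component}.
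\end{itemize}

\subsection{Linear estimates}

For $0<\kappa\le\frac1{32}$ put
\[
\|v\|_\kappa=\sup_\Gamma e^{-\kappa|y|^2}|v|,\qquad \|v\|_{\kappa,l}=\sum_{i\le l}\|D^iv\|_\kappa .
\]
For initial data only spatial derivatives are counted. Solutions on $\Gamma$ are always assumed to have $\|v(t)\|_{1/32}$ locally bounded in $t$.

\begin{definition}
Let $\cA v=a^{il}\nabla_{il}v-\frac12y\cdot\nabla_yv+a_1^i\nabla_iv+a_0v$ have smooth coefficients, with $a^{il}$ scalar and $a_1^i,a_0$ matrices. We say that $\cA$ is:
\begin{itemize}
\item \emph{$\Lambda$-admissible} if $\Lambda^{-1}\yy^{-1/3}\le a\le2$, $|a_1|+|a_0|\le\Lambda\yy^{1/3}$, and the first two derivatives of $a,a_1,a_0$ are at most $\Lambda\yy^\Lambda$;
\item \emph{$\delta$-close to $L$} if the coefficients of $\cA-L$ have $C^2$ norm at most $\delta$ on $\{|y|\le1/\delta\}$;
\item \emph{almost symmetric} if, for all $\sigma\in G$, the coefficients of $\sigma\cA\sigma^{-1}-\cA$ vanish for $|y|>t$ and are at most $e^{-\gamma t-\sqrt t}$.
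\end{itemize}
\end{definition}

Interior Schauder estimates hold for admissible operators with the loss of a power of $\yy$. This follows by rescaling parabolic balls whose radius is a negative power of $\yy$. On such balls the Gaussian weights are comparable to constants.

\begin{lemma}\label{lem:step}
Let $\cA$ be $\Lambda$-admissible, let $v_t=\cA v+f$ on $\Gamma\times[t,t+1]$, and put $E=\sup\|f\|_\kappa$. Then $\sup\|v\|_\kappa\le C(\|v(t)\|_\kappa+E)$. For each $\eta>0$ there are $\delta$ and $C_\eta$ such that, if $\cA$ is $\delta$-close to $L$,
\[
\|v(t+1)-e^Lv(t)\|_\kappa\le\eta\|v(t)\|_\kappa+C_\eta E .
\]
The constants depend on $\Lambda$ and $\kappa$. Also, $e^L$ is compact on the space of continuous functions with $\|v\|_\kappa<\infty$.
\end{lemma}

This space lies in $L^2$ and contains all the eigenfunctions. So the nonzero spectrum of $e^L$ on it consists of the exponentials of the eigenvalues listed above.

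For $\beta\in\{0,\frac12\}$, let $E_\beta$ be the span of the symmetric eigenfunctions with eigenvalue $>\beta$ and the mean zero eigenfunctions with eigenvalue $\ge\beta$. Let $\Pi_\beta$ be the $L^2$ projection to $E_\beta$. Note that $E_{1/2}\subset E_0$ and $\dim E_{1/2}=N-k+1$. Set
\[
[v]_t=\|\bar v(t)\|_\kappa+e^{\gamma t}\|\tilde v(t)\|_\kappa .
\]

\begin{lemma}\label{lem:dich}
Given $\Lambda,\kappa,\beta$ and a compact interval $I\subset(\beta,\beta+\gamma)$, there are $\delta,t_*,C$ with the following property. Let $t_*\le t_1<t_2$ be integers, and let $\mu>0$ satisfy $(\log\mu)'\in I$. Suppose that $\cA$ is $\Lambda$-admissible, $\delta$-close to $L$ and almost symmetric on $[t_1,t_2]$. If $v_t=\cA v+f$ and $v(t_1)=v_0+\xi$ with $\xi\in E_\beta$, then
\[
\sup_{[t_1,t_2]}\frac{[v]_t}{\mu(t)}\le C\left(\frac{e^{\gamma t_1}\|v_0\|_{\kappa,3}}{\mu(t_1)}+\frac{[\Pi_\beta v]_{t_2}}{\mu(t_2)}+\sup_{[t_1,t_2]}\frac{[f]_t+\|f(t)\|_{\kappa,1}}{\mu(t)}\right).
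\]
\end{lemma}

\section{The extension step}\label{s:ext}

At distance $\sqrt t$ the radius of the rescaled flow can differ from $\varrho$ by a definite amount. The following definition allows for this.

\begin{definition}
Let $0<\delta\le\frac1{10}$. We say that $\Sigma_t$ is a \emph{$(\delta,K)$-neck} in $Q_R$ if it is a graph in $Q_R$ with
\[
-\delta\le u^0\le K,\qquad |u'|+\sum_{1\le i\le1/\delta}|\nabla^iu|\le\delta .
\]
\end{definition}

\subsection{Short time stability}

\begin{lemma}\label{lem:ext}
Given $\delta$ and $K\ge1$, there are $\delta'>0$ and $R_0$ as follows. Suppose that $R_0\le R\le e^{t/4}$, that $\Sigma_\tau$ is a $(\delta,8K)$-neck in $Q_R$ for $\tau\in[t-1,t]$, and that at time $t$
\[
-\delta'\le u^0\le K,\qquad|u'|+|\nabla u|\le\delta' .
\]
Then $\Sigma_\tau$ is a $(\delta,8K)$-neck in $Q_{3R/2}$ for $\tau\in[t+1,t+2]$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta'\to0$ and $R\to\infty$. Undo the rescaling so that $\Sigma_t$ becomes the time $-1$ slice of a blowup of the flow. Since $\frac32e^{-1/2}<0.95$, the conclusion fails at a point of $Q_{0.95R}$. Translate this point to the origin and pass to a limit by (F2).

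At time $-1$ the limit is either empty or a round cylinder parallel to $\Gamma$, of radius $r\in[\varrho,\varrho+K]$. In the first case it stays empty. In the second it is smooth up to time $-1$, so by (F3) it continues as the shrinking cylinder, and the convergence is smooth. Its rescaled radius at time $\tau$ is
\[
\big(\varrho^2+e^{\tau-t}(r^2-\varrho^2)\big)^{1/2}\in[\varrho,\varrho+e^2K].
\]
As $e^2<8$, both cases contradict the failure of the conclusion.
\end{proof}

\subsection{From the core to large radii}

\begin{proposition}\label{prop:ext}
Given $\delta$ and $K\ge1$, there are $R_1,R_2$ as follows. Let $R\ge R_2$ and $t\ge20\log R$, and let $b$ be positive semidefinite with $|b|\le(K-1)R^{-2}$. Suppose that for $\tau\in[t-10\log R,t]$ the flow $\Sigma_\tau$ is a graph in $Q_{R_1}$ with $\|u-P_b\|_{C^2}\le R^{-3}$. Then $\Sigma_t$ is a $(\delta,8K)$-neck in $Q_R$.
\end{proposition}

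\begin{proof}
Decrease $\delta$ so that $(\delta,8K)$-necks have $|A|^2\le0.55$. Let $\Box=\partial_\tau-\Delta_\Sigma+\frac12\nabla_{X^T}$, where points move in the normal direction. For a fixed function $f$ on $\R^N$,
\[
\Box f=\tfrac12\,df(X)-\tr_\Sigma\operatorname{Hess}f+e^{-\tau/2}df(\mathbf G^\perp).
\]
Define
\[
W=|z|^2+\sum_i|\partial_{y_i}^\perp|^2,\qquad F=|x|^2+|z|^2-2j-2\varrho P_b(y).
\]
Under unforced MCF, a constant vector $e$ satisfies $(\nabla^\perp_s-\Delta^\perp)e^\perp=\langle A_{il},e^\perp\rangle A_{il}$. On a neck the curvature is bounded, so after rescaling the forcing changes this by $O(e^{-\tau/2})$. It follows that on a $(\delta,8K)$-neck inside $Q_R$,
\begin{equation}\label{eq:box}
\Box W\le1.1\,W+Ce^{-\tau/2},\qquad|\Box F-F|\le3W+Ce^{-\tau/2}.
\end{equation}
Here $e^{-\tau/2}\le R^{-5}$ throughout the given time interval.

We will choose $m\ge6$, then $R_1$, then $R_2$. Let $r(\tau)=Re^{(\tau-t)/10}$, and define $\tau_0$ by $r(\tau_0)=R_1/2$. We claim that $\Sigma_\tau$ is a $(\delta,8K)$-neck in $Q_{r(\tau)}$ for $\tau_0\le\tau\le t$. For $\tau\le\tau_0+2$ this follows from the hypothesis and interior estimates. Suppose that it holds up to a time $\tau_1\ge\tau_0+2$.

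For $R_1$ large, on the region $R_1/2\le|y|\le r(\tau)$ we have
\[
\Box|y|^{5/2}\ge1.2\,|y|^{5/2},\qquad\Box(|y|/r)^m\ge\tfrac m3(|y|/r)^m .
\]
For $|y|\le R_1/2$ the hypothesis gives $W+|F|\le C(R_1,K)R^{-3}$. On $|y|=r(\tau)$ we have $W+|F|\le C(K)$. At time $\tau_0$ the region has empty interior. Apply the maximum principle to \eqref{eq:box}, first for $W$ and then for $\pm F$. For $\tau\le\tau_1$ this gives
\[
W+|F|\le C(R_1,K)R^{-3}\yy^{5/2}+C(K)(|y|/r)^m .
\]
On $|y|\le0.9\,r(\tau)$ the right side is as small as we wish, if first $m$ and then $R_2$ are large. So there $u'$ is small and $\varrho+u^0$ is close to $(\varrho^2+2\varrho\langle by,y\rangle)^{1/2}$. This function takes values in $[\varrho,\varrho+K-1]$ and has gradient $O(1/R)$. By interpolation $\nabla u$ is also small.

Thus Lemma \ref{lem:ext} applies at time $\tau_1-1$ with radius $0.9\,r(\tau_1-1)\le r(\tau_1-2)$. Since $1.35\,r(\tau_1-1)\ge r(\tau_1+1)$, the claim holds up to time $\tau_1+1$. Induction completes the proof.
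\end{proof}

\section{Uniqueness and the cylindrical scale}\label{s:unique}

Let $R_1$ be given by Proposition \ref{prop:ext} for $\delta=\frac1{10}$ and $K=1$. Let $d(t)$ be the infimum of $\|u(t)\|_{C^2}$ over all frames in which $\Sigma_t$ is a graph in $Q_{2R_1}$.

\begin{proposition}\label{prop:unique}
There is $\epsilon>0$ with the following property. Suppose that $t_0\ge1/\epsilon$ and $d(t)\le\epsilon$ for all $t\ge t_0$. Then there is a fixed frame in which, for all $K\ge1$ and $\delta$, and all $t\ge T(K,\delta,t_0)$:
\begin{enumerate}
\item $\Sigma_t$ is a $(\delta,C(t_0)K^2)$-neck in $Q_{K\sqrt t}$;
\item $\|u\|_{C^2}\le C(K,t_0)/t$ on $|y|\le K$;
\item $|D^i\tilde u|\le e^{-2\gamma t}$ on $|y|<K\sqrt t$, for all $i\le1/\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: The equation for the slow modes.}
Let $J=10j$ and $\eta=1/(1000J)$, and define
\[
\omega(t)=\sup_{\tau\ge t_0}e^{-\eta|t-\tau|}d(\tau)+\epsilon e^{-\eta(t-t_0)} .
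\]
Then $d\le\omega\le2\epsilon$, the function $\log\omega$ is $\eta$-Lipschitz, and $e^{-t/2}\le\omega(t)^{100}$. In this step the constants do not depend on $\epsilon$ or $t_0$.

Fix an integer $i\ge i_1:=\lceil t_0+8J\log(1/\epsilon)\rceil$. Write $\omega=\omega(i)$, $\ell=\log(1/\omega)$ and $I_\nu=[i-\nu J\ell,i+\nu J\ell]$. Then $I_4\subset[t_0,\infty)$, and $d\le\omega^{0.996}$ on $I_4$. The normal speed in the ball $B_{2R_1}$ is at most $C(d+e^{-t/2})$. So over $I_4$ the nearly optimal cylinders turn by at most $C\ell\omega^{0.996}$. In one fixed frame we therefore have
\begin{equation}\label{eq:core}
\|u\|_{C^2}\le C\omega^{0.995}\quad\text{in }Q_{R_1}\text{ for }t\in I_4 .
\end{equation}
By Proposition \ref{prop:ext} with $b=0$, the flow is a $(\frac1{10},8)$-neck in $Q_{4R}$ on $I_3$, where $R=\omega^{-1/4}$.

On this neck \eqref{eq:graph} gives
\[
(\partial_t-a^{il}\nabla_{il}+\tfrac12y\cdot\nabla_y)|u|^2\le C|u|^2+Ce^{-t/2}.
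\]
For a large fixed $m$, the functions $|y|^m$ and $e^{-t}|y|^m$ are strict supersolutions outside a fixed compact set. We may assume that $R_1$ was chosen so large that this set lies in $\{|y|<R_1/2\}$. We take $m\ge8$, so that $|u|^2\le C\omega^2|y|^m$ at the outer boundary. Comparison with $C(\omega^{1.99}+e^{-(t-\min I_3)})|y|^m$, followed by interior estimates, gives
\begin{equation}\label{eq:poly}
\sum_{l\le4}|D^lu|\le C\omega^{0.995}\yy^C\quad\text{for }|y|\le3R,\ t\in I_2 .
\end{equation}

Let $U=\phi(|y|/R)u$, and consider a change of frame by $e^\Omega$, with $\Omega\in\fm$ and $|\Omega|\le\omega^{1/2}$. The derivative in $\Omega$ of the rotation component of $U(i)$ is close to a fixed isomorphism. So this component vanishes for exactly one such $\Omega$, and $|\Omega|\le C\omega^{0.995}$. Call the resulting frame $g_i$. It is determined up to the stabiliser of $\Gamma$. Estimate \eqref{eq:core}, and hence \eqref{eq:poly}, also holds in the frame $g_i$, which we now use.

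By \eqref{eq:poly}, $\|U_t-LU\|_{L^2}\le C\omega^{1.99}$ on $I_2$, since the cutoff and forcing errors are much smaller. The nonzero eigenvalues of $L$ have modulus at least $4\gamma$, and $e^{-4\gamma J\ell}=\omega^5$. Integrate the stable modes forwards and the unstable modes backwards from the ends of $I_2$. Both are then $O(\omega^{1.99})$ on $I_1$, and the kernel component has derivative $O(\omega^{1.99})$. Let $P_{b_i}$ be the kernel component of $U(i)$. We obtain
\begin{equation}\label{eq:near}
U(t)=P_{b_i}+O(\omega^{1.9})\quad\text{for }|t-i|\le2 .
\end{equation}
This holds in $L^2$ and, by interior estimates, in $C^2$ on each fixed compact subset of $\{|y|<R/2\}$.

Now project \eqref{eq:graph} to $\ker L$ for $t\in[i,i+1]$. The cubic terms are $O(\omega^{2.9})$. In the quadratic term we may replace $U$ by $P_{b_i}$ at a cost of $O(\omega^{2.8})$: move all derivatives off $U-P_{b_i}$ by integration by parts, and use \eqref{eq:poly} and \eqref{eq:near}. What remains is $-P_{b_i}^2/(2\varrho)$, which is symmetric. Hence the rotation component of $U(i+1)$ is $O(\omega^{2.8})$. Choosing the representative $g_{i+1}$ closest to $g_i$, we conclude that
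\begin{equation}\label{eq:riccati}
|g_{i+1}-g_i|+\Big|b_{i+1}-b_i+\frac4\varrho b_i^2\Big|\le C\omega(i)^{2.8}.
\end{equation}

\medskip
\textbf{Step 2: Solving the recurrence.}
Write $\omega_i=\omega(i)$ and $e_i=e^{-\eta(i-i_1)}$. By \eqref{eq:near}, $d\le C|b_l|+C\omega_l^{1.9}$ on $[l,l+1]$. Also $|b_{l+1}-b_l|\le C\omega_l^{1.9}$. Since $\log\omega$ is $\eta$-Lipschitz, it follows that
\[
e^{-\eta|l-i|}\sup_{[l,l+1]}d\le C|b_i|+C\epsilon^{0.9}\omega_i\qquad(l,i\ge i_1).
\]
Take the supremum over $l$. For small $\epsilon$ this gives $\omega_i\le C|b_i|+C\epsilon e_i$. The trace of \eqref{eq:riccati} now yields
\[
\tr b_{i+1}\le\tr b_i-\tfrac2\varrho|b_i|^2+Ce_i^2 .
\]
We fix $\epsilon$ at this point. As $b_i$ is bounded, $\sum|b_i|^2$ converges and $b_i\to0$. Summing the last inequality gives
\[
S_i:=\sum_{l\ge i}(|b_l|^2+e_l^2)\le C(|b_i|+e_i).
\]
Thus $S_i^2\le C(S_i-S_{i+1})$, so $S_{i+1}^{-1}-S_i^{-1}\ge1/C$ and $S_i\le C(t_0)/i$.

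Summing \eqref{eq:riccati} from $i$ to $\infty$ gives first $|b_i|\le CS_i$, so that $\omega_i\le C/i$. It then gives
\[
g_i=g_\infty+O(i^{-1.8}),\qquad b_i=b_i^++O(i^{-1.8}),\qquad b_i^+:=\frac4\varrho\sum_{l\ge i}b_l^2\ge0 .
\]
We work in the frame $g_\infty$ from now on. Assertion (2) follows from \eqref{eq:near}. Moreover, $u(\tau)=P_{b_i^+}+O(i^{-1.8})$ in $C^2$ on fixed compact sets when $|\tau-i|\le10\log i$. So Proposition \ref{prop:ext} applies for large $t$, with $R=K\sqrt t$ and $b=b^+_{\lfloor t\rfloor}$. This proves (1).

\medskip
\textbf{Step 3: Exponential symmetry.}
Given $K$, choose $\kappa\le\frac1{32}$ with $\kappa K^2\le\gamma/2$, and put $K'=\kappa^{-1/2}\ge2K$. For $\Omega\in\fm$ with $|\Omega|\le2/t$, let $u^\Omega$ be the graph function in the frame $g_\infty e^\Omega$, and let
\[
U^\Omega=\phi\big(|y|/(K'\sqrt t)\big)u^\Omega .
\]
By (1), this is defined for large $t$, and it is uniformly Lipschitz in $\Omega$ for the norm $\|\cdot\|_\kappa$. As in Step 1, there is $\Omega_i=O(i^{-1.8})$ for which $U^{\Omega_i}(i)$ has no rotation component. Let $w_i$ be the mean zero part of $U^{\Omega_i}(i)$.

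For $\sigma\in G$, the functions $u^\Omega$ and $\sigma u^\Omega$ solve the same equation apart from the forcing term. So $U^\Omega-\sigma U^\Omega$ solves an equation $v_t=\cA v+f$ on $\Gamma$, where we interpolate $\cA$ to $L$ outside the support of the cutoff. The operator $\cA$ is $\Lambda(K')$-admissible and $o(1)$-close to $L$. The cutoff error is supported in $|y|\ge K'\sqrt t$, where the weight is at most $e^{-t}$. Hence $\|f\|_\kappa\le Ce^{-t/2}$.

Apply Lemma \ref{lem:step} and average over $\sigma$. For any $\eta'>0$ and large $i$, the mean zero part of $U^{\Omega_i}(i+1)$ differs from $e^Lw_i$ by at most $\eta'\|w_i\|_\kappa+C_{\eta'}e^{-i/2}$. Since $e^Lw_i$ has no rotation component,
\[
|\Omega_{i+1}-\Omega_i|+\|w_{i+1}-e^Lw_i\|_\kappa\le C\eta'\|w_i\|_\kappa+C_{\eta'}e^{-i/2}.
\]
The sequence $w_i$ is bounded, and it lies in a subspace on which the eigenvalues of $L$ are $\frac12$ or at most $-4\gamma$. Sum the stable part forwards from a large fixed index, and the unstable part backwards from infinity. For small $\eta'$ this bounds $\sup_i\|w_i\|_\kappa/(e^{-3\gamma i}+\nu)$ independently of $\nu>0$.

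Thus $\|w_i\|_\kappa\le Ce^{-3\gamma i}$. Since $\Omega_i\to0$, the same bound holds for $|\Omega_i|$. Lemma \ref{lem:step} covers the intermediate times, so $|\tilde u|\le Ce^{-5\gamma t/2}$ on $|y|\le K\sqrt t$. By (1) and \eqref{eq:graph}, each derivative of $u$ is bounded there by a power of $t$. Interpolation gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We claim that there are $t_0$ and a neighbourhood of $p$ such that Proposition \ref{prop:unique} applies, with this $t_0$, at every centre $q$ in the neighbourhood with $\Theta(q)\ge\Theta(p)$.

Choose $t_i\to\infty$ along which the rescaled flow at $p$ converges to a cylinder. If the claim fails, there are centres $q_i\to p$ with $\Theta(q_i)\ge\Theta(p)$ for which $d\le\epsilon$ on $[t_i,t_i+1]$ but not on $[t_i,\infty)$. Let $\tau_i$ be the supremum of those $\tau$ with $d\le\epsilon$ on $[t_i,\tau]$.

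By (F1) and (F2), the rescaled flows at $q_i$, translated in time by $\tau_i$, subconverge to a static unforced rescaled flow with $d\le\epsilon$. Proposition \ref{prop:unique} applies to this limit, which is therefore a multiplicity one cylinder. (This is the rigidity theorem of \cite{CIM,CM19}.) The convergence is then smooth, so $d<\epsilon$ on $[\tau_i-1,\tau_i+1]$ for large $i$. This contradicts the choice of $\tau_i$.
\end{proof}

The convergence to $\Gamma_q$ is uniform in $q\in Z$, so $q\mapsto\Gamma_q$ is continuous.

\section{Smooth dependence on the singular point}\label{s:smooth}

\subsection{Localisation}

We may assume that $\Gamma_p=\Gamma$ and that $\mathcal O$ is a small compact neighbourhood. Then $\Gamma_q=e^{\Omega(q)}\Gamma$, with $\Omega:Z\to\fm$ continuous and $\Omega(p)=0$. We use parameters $\zeta=(X_0,s_0,\Omega)\in\R^N\times\R\times\fm$ and consider the compact set
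\[
\cZ=\{(q,\Omega(q)):q\in Z\}.
\]
Let $u(\zeta)$ be the graph function of \eqref{eq:rescale} with $g=e^\Omega$, wherever it is defined. All estimates below are uniform over $\cZ$.

Apply Proposition \ref{prop:unique}, letting $K\to\infty$ and $\delta\to0$ slowly enough. We obtain a smooth increasing function $R(t)\le t/100$, with bounded derivatives, such that
\begin{equation}\label{eq:R}
R(t)^2/t\to\infty
\end{equation}
and the following holds. For $\zeta\in\cZ$ and large $t$, the flow is a graph in $Q_{10R(t)}$ with
\begin{equation}\label{eq:bounds}
-\tfrac1{10}\le u^0\le C\log(2+|y|),\quad |u'|+|\nabla^{i+1}u|\le C_i,\quad|D^i\tilde u|\le C_ie^{-2\gamma t}
\end{equation}
for all $i\ge0$. For the first bound, note that $u^0\le C$ on $|y|\le\sqrt t$, and that we can arrange $u^0\le\log t$ on the whole region. Also $u(\zeta)\to0$ smoothly on compact sets.

Changing $\zeta$ moves $\Sigma_t$ by a similarity and shifts its time. By \eqref{eq:rescale}, the size of this change in $Q_{10R(t)}$ is at most $Ce^tR(t)$ times the change in $\zeta$. Hence, if $\operatorname{dist}(\zeta,\cZ)\le e^{-2t}$, then $u(\zeta)$ is defined at time $t$ on $|y|\le8R(t)$, it is smooth in $\zeta$, and
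\begin{equation}\label{eq:crude}
|\partial_\zeta^\alpha D^iu(\zeta)|\le Ct^Ce^{2|\alpha|t},\qquad C=C(\alpha,i).
\end{equation}

Put $\chi=\phi(|y|/R(t))$ and $U(\zeta)=\phi(|y|/3R(t))\,u(\zeta)$. We write $\cN(\zeta,\cdot)$ to show the dependence of the forcing term on $\zeta$. Define $\mathcal E(\zeta)$ by requiring that $V=U(\zeta)$ solve
\begin{equation}\label{eq:model}
V_t=LV+\chi\,\cN(\zeta,V)+\mathcal E(\zeta)\qquad\text{on }\Gamma .
\end{equation}
The error $\mathcal E(\zeta)$ is supported in $R(t)\le|y|\le6R(t)$ and obeys the bounds \eqref{eq:crude}. From now on we treat it as a given source term.

For $\zeta_0\in\cZ$, let $\cA_{\zeta_0}$ be the linearisation in $V$ of \eqref{eq:model} at $U(\zeta_0)$. By \eqref{eq:bounds} it is $\Lambda$-admissible for a fixed $\Lambda$. For large $t$ it is almost symmetric and arbitrarily close to $L$. Fix an integer $t_1$ such that the hypotheses of Lemma \ref{lem:dich} hold for $t\ge t_1$, with room to spare, for $\kappa=\frac1{32}$, $I=\{\beta+\gamma/2\}$ and both values of $\beta$.

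\subsection{Construction of the Taylor series}

Let $\cT_\beta$ be the space of smooth $v$ on $\Gamma\times[t_1,\infty)$ such that, for every $i\ge0$ and every $\varepsilon>0$,
\[
|D^iv|+e^{\gamma t}|D^i\tilde v|\le C_{i,\varepsilon}\,e^{\beta t+\varepsilon(t+|y|^2)} .
\]
By \eqref{eq:bounds}, $U(\zeta_0)\in\cT_0$. By \eqref{eq:R}, every exponential $e^{Ct}$ is at most $C_\varepsilon e^{\varepsilon|y|^2}$ on the support of $\mathcal E$. Together with \eqref{eq:crude}, this gives the key fact that
\begin{equation}\label{eq:E}
\partial^\alpha_\zeta\mathcal E(\zeta_0)\in\cT_0\quad\text{for every }\alpha .
\end{equation}

\begin{lemma}\label{lem:solve}
Let $f\in\cT_\beta$, and let $v_0$ be smooth with all derivatives of polynomial growth. There is exactly one $\xi\in E_\beta$ for which the solution of
\[
v_t=\cA_{\zeta_0}v+f,\qquad v(t_1)=v_0+\xi
\]
lies in $\cT_\beta$. The bounds for $\xi$ and $v$ depend on $\zeta_0$ only through the bounds for $f$ and $v_0$.
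\end{lemma}

\begin{proof}
The initial value problem is solvable by exhaustion, using the barriers in the proof of Lemma \ref{lem:step}. Let $\mu=e^{(\beta+\gamma/2)t}$ and $\kappa=\frac1{32}$. For each integer $T>t_1$, the affine map $\xi\mapsto\Pi_\beta v(T)$ of $E_\beta$ is injective by Lemma \ref{lem:dich}. So it has a zero, and the corresponding solution satisfies $[v]_t\le C\mu(t)$ on $[t_1,T]$. Letting $T\to\infty$ along a subsequence gives a $\xi$ for which this bound holds for all $t$.

Now let $\varepsilon>0$ be small. Apply Lemma \ref{lem:dich} on $[t_\varepsilon,T]$, with $t_\varepsilon$ large, $\kappa=\varepsilon$ and
\[
\mu=e^{(\beta+\varepsilon)t}+\nu e^{(\beta+3\gamma/4)t},\qquad\nu>0 .
\]
The initial term is bounded by Lemma \ref{lem:step} and Schauder estimates. The final term tends to zero as $T\to\infty$, by the bound just proved and because all norms on $E_\beta$ are equivalent. Letting $\nu\to0$ gives the estimate defining $\cT_\beta$ for $i=0$. Schauder estimates give the bounds for $D^iv$, and interpolation gives those for $D^i\tilde v$.

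For uniqueness, apply Lemma \ref{lem:dich} to the difference of two solutions and let $t_2\to\infty$.
\end{proof}

Fix $\zeta_0\in\cZ$. We look for formal power series
\[
V=\sum_\alpha V_\alpha(\zeta-\zeta_0)^\alpha,\qquad\Psi=\sum_\alpha\Psi_\alpha(\zeta-\zeta_0)^\alpha,\qquad V_\alpha\in\cT_0,\quad\Psi_\alpha\in E_0,
\]
with $V_0=U(\zeta_0)$ and $\Psi_0=0$, such that $V$ solves \eqref{eq:model} and
\begin{equation}\label{eq:init}
V(t_1)=U(\zeta)(t_1)+\Psi .
\end{equation}
Thus $\Psi$ is the correction to the initial data that formally keeps the flow converging to $\Gamma$ when the centre and the frame are moved.

At order $\alpha\ne0$ the equation is $\partial_tV_\alpha=\cA_{\zeta_0}V_\alpha+f_\alpha$. The source $f_\alpha$ is the sum of $\partial_\zeta^\alpha\mathcal E(\zeta_0)/\alpha!$ and of derivatives of $\chi\cN$ at $(\zeta_0,V_0)$ applied to coefficients of lower order. If we drop the forcing and replace $V_0$ and the lower coefficients by their $G$-averages, the latter terms become symmetric. Each of these changes carries a factor $e^{-\gamma t}$. With \eqref{eq:E}, this shows inductively that $f_\alpha\in\cT_0$. So Lemma \ref{lem:solve} determines all $V_\alpha$ and $\Psi_\alpha$.

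A second series will identify the tangent planes of $S$. Write $E_0=E_{1/2}\oplus E'$. For $\xi'\in E'$, we solve the linearisation of \eqref{eq:model} along the formal solution $V$:
\begin{equation}\label{eq:lin}
\dot V_t=L\dot V+\chi\,d_V\cN(\zeta,V)\dot V,\qquad\dot V(t_1)=\xi'+\Phi\xi' .
\end{equation}
Here $\dot V$ is a formal series with coefficients in $\cT_{1/2}$, and $\Phi$ is a formal series with coefficients in $\operatorname{Hom}(E',E_{1/2})$. At each order the source is linear in the lower coefficients of $\dot V$, so it lies in $\cT_{1/2}$. Lemma \ref{lem:solve} with $\beta=\frac12$ therefore determines $\dot V$ and $\Phi$.

\subsection{Compatibility at nearby points}

\begin{proposition}\label{prop:whitney}
There are $C^\infty$ functions $\Psi$ and $\Phi$ of $\zeta$ whose Taylor series at every $\zeta_0\in\cZ$ are the series just constructed.
\end{proposition}

\begin{proof}
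Let $\zeta_0,\zeta_0'\in\cZ$, with $h=|\zeta_0-\zeta_0'|$ small, and fix $\zeta$ with $|\zeta-\zeta_0|\le h$. In this proof $V,\dot V$ denote the series at $\zeta_0$, truncated at order $m$ and evaluated at $\zeta$. Likewise $V',\dot V'$ denote those at $\zeta_0'$. Put $\ell=\log(1/h)$ and
\[
\cD(J)=\{t_1\le t\le J\ell,\ |y|^2\le J\ell\}.
\]
We claim that, given $l$ and $J$, for all large $m$ and then all small $h$,
\begin{equation}\label{eq:claim}
\|V-V'\|_{C^4(\cD(J))}\le h^l,\qquad\|\dot V-\dot V'\|_{C^4(\cD(J))}\le h^l|\xi'| .
\end{equation}
We take $\kappa=\frac1{32}$, and we will choose $J\ll J_1\ll J_2\ll m$.

\medskip
\textbf{Step 1: $V$ and $V'$ almost solve the same equation.}
On $\cD(J_2)$, each derivative of an element of $\cT_0$ is $O(h^{-\varepsilon})$ for every $\varepsilon>0$. So $V-U(\zeta_0)$ is $O(h^{1/2})$ there, and its mean zero part is $O(h^{1/2}e^{-\gamma t})$. By Taylor's theorem, $V$ solves \eqref{eq:model} on $\cD(J_2)$ up to $O(h^m)$, provided that $\mathcal E$ is replaced by its Taylor polynomial of order $m$ at $\zeta_0$. These bounds hold with any fixed number of derivatives, and the same statements hold for $V'$.

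The two Taylor polynomials of $\mathcal E$ differ by $O(h^{m/2})$ on $\cD(J_2)$. Indeed, for $t\le\ell/4$ we have $h\le e^{-2t}$. By \eqref{eq:crude}, both polynomials are then within $Ct^C(he^{2t})^{m+1}\le Ch^{m/2}$ of $\mathcal E(\zeta)$. For $t\ge\ell/4$ and small $h$, \eqref{eq:R} gives $R(t)^2>J_2\ell$, so both vanish on $\cD(J_2)$.

Hence $v=V-V'$ satisfies
\[
v_t=\cA v+O(h^{m/2})\quad\text{on }\cD(J_2),
\]
where $\cA$ is the average of the linearisations along the segment from $V'$ to $V$. Interpolate $\cA$ to $L$ in the region $J_2\ell/2\le|y|^2\le J_2\ell$, and set $\cA=L$ beyond it. The resulting operator satisfies the hypotheses of Lemma \ref{lem:dich} for $t_1\le t\le J_2\ell$. For almost symmetry we use that $h^{1/2}t^C\ll e^{-\sqrt t}$ in this range.

\medskip
\textbf{Step 2: The first estimate in \eqref{eq:claim}.}
Let $w=\phi(4|y|/\sqrt{J_2\ell})\,v$. The cutoff error is supported in $|y|^2\ge J_2\ell/16$, where the weight is at most $h^{\kappa J_2/16}$. So $w_t=\cA w+f$ on all of $\Gamma$, with
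\[
\|f\|_{\kappa,1}\le C\vartheta,\qquad\vartheta:=h^{m/2}+h^{\kappa J_2/20}.
\]
By \eqref{eq:init} and the smoothness of $U(\zeta)(t_1)$ in $\zeta$, we have $w(t_1)=v_0+\xi$ with $\xi\in E_0$ and $\|v_0\|_{\kappa,3}\le C\vartheta$. At $t_2=\lceil J_1\ell\rceil$ we have $[w]_{t_2}\le C$, by Step 1 and \eqref{eq:bounds}. Lemma \ref{lem:dich} with $\beta=0$ and $\mu=e^{\gamma t/2}$ gives
\[
\sup_{[t_1,t_2]}e^{-\gamma t/2}[w]_t\le C\big(h^{\gamma J_1/2}+h^{-\gamma J_1}\vartheta\big).
\]
On $\cD(J)$, removing the weights costs at most a factor $h^{-J}$. Choosing $J_1$, then $J_2$, then $m$, we make $|v|$ smaller there than any given power of $h$. All derivatives of $v$ are $O(h^{-1})$, so interpolation gives the $C^4$ bound.

\medskip
\textbf{Step 3: The second estimate in \eqref{eq:claim}.}
Let $|\xi'|=1$. On $\cD(J_2)$ the truncated series $\dot V$ and $\dot V'$ solve \eqref{eq:lin}, along $V$ and $V'$ respectively, up to $O(h^{m-J_2})$. Apply Step 2 with $J_2$ in place of $J$. It shows that, for large $m$, the coefficients of these two equations differ in $C^1$ by an arbitrarily high power of $h$. So $\dot V-\dot V'$ solves the linearised equation along $V$ up to $O(h^{J_2})$. Its initial value lies in $E_{1/2}$.

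Cut it off as before, to obtain a function $\dot w$ with $[\dot w]_{t_2}\le h^{-1}e^{t_2/2}$. Lemma \ref{lem:dich} with $\beta=\frac12$ and $\mu=e^{(1+\gamma)t/2}$ gives
\[
\sup_{[t_1,t_2]}e^{-(1+\gamma)t/2}[\dot w]_t\le C\big(h^{\gamma J_1/2-1}+h^{\kappa J_2/20-J_1}\big).
\]
We conclude as in Step 2. This proves \eqref{eq:claim}.

\medskip
\textbf{Step 4: Extension.}
Whitney's theorem \cite{Whitney} states that formal series $P_{\zeta_0}$, given at the points of a compact set, are the Taylor series of one $C^\infty$ function provided that their truncations at each order $l$ satisfy
\[
|\partial^\alpha(P^l_{\zeta_0}-P^l_{\zeta_0'})(\zeta_0)|\le C_l|\zeta_0-\zeta_0'|^{l+1-|\alpha|}\qquad(|\alpha|\le l).
\]
Evaluate \eqref{eq:claim} at $t=t_1$ on $|y|\le1$. For large $m$, the order $m$ truncations of $\Psi$ at $\zeta_0$ and $\zeta_0'$ then differ by $O(h^{l+1})$ on the whole ball $|\zeta-\zeta_0|\le h$. They are polynomials of degree at most $m$, so their derivatives of order $\alpha$ differ by $O(h^{l+1-|\alpha|})$. The coefficients of each order are bounded on $\cZ$, so the same estimate holds for the truncations at order $l$. The same argument applies to $\Phi$.
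\end{proof}

\subsection{Proof of smooth dependence}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Write $\Psi=\Psi_1+\Psi'$ according to $E_0=E_{1/2}\oplus E'$, and set
\[
\Xi=\Psi_1-\Phi\Psi' .
\]
Both $\Psi$ and $\Xi$ are smooth and vanish on $\cZ$. We compute the kernel of $d\Xi$ at $\zeta_0=(q,\Omega)\in\cZ$.

Let $\dot\zeta=(\dot X,\dot s,\dot\Omega)$ be a tangent vector. Let $\partial U$ be the derivative of $U(\zeta)$ in this direction, and let $\partial V\in\cT_0$ be the corresponding first order coefficient of $V$. Both solve the derivative of \eqref{eq:model}. So $\partial V-\partial U$ solves $v_t=\cA_{\zeta_0}v$, and by \eqref{eq:init} its initial value is $d\Psi(\dot\zeta)$. By the uniqueness in Lemma \ref{lem:solve}, a solution of this equation with initial value $\xi_1+\xi'\in E_{1/2}\oplus E'$ lies in $\cT_{1/2}$ exactly when $\xi_1=\Phi(\zeta_0)\xi'$. Since $\cT_0\subset\cT_{1/2}$ and $\Psi(\zeta_0)=0$, we obtain
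\begin{equation}\label{eq:criterion}
d\Xi(\dot\zeta)=0\iff\partial U\in\cT_{1/2},\qquad\quad d\Psi(\dot\zeta)=0\implies\partial U\in\cT_0 .
\end{equation}

We can read off $\partial U$ from \eqref{eq:rescale}. The normal variation of $\Sigma_t$ is
\[
\dot s\,(e^t\mathbf H+e^{t/2}\mathbf G^\perp)-e^{t/2}(e^{-\Omega}\dot X)^\perp-(\Omega^\sharp X)^\perp,
\]
where $\Omega^\sharp=e^{-\Omega}\,d\exp_\Omega(\dot\Omega)$. There are three cases.
\begin{itemize}
\item If $\dot s\ne0$, then $\partial U$ grows like $e^t$ on compact sets. So it is not in $\cT_{1/2}$.
\item If $\dot s=0$ and $\dot X\notin Y_q$, then $e^{-t/2}\partial U$ converges on compact sets to a nonzero translation mode. This mode has mean zero, so again $\partial U\notin\cT_{1/2}$.
\item If $\dot s=0$ and $\dot X\in Y_q$, then $\mathbf e=e^{-\Omega}\dot X$ is a $y$-direction. Up to the cutoff, $\partial U$ is $e^{t/2}\partial_{\mathbf e}u$ plus a term whose derivatives grow polynomially. By \eqref{eq:bounds}, $\partial U\in\cT_{1/2}$.
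\end{itemize}
Therefore
\begin{equation}\label{eq:kernel}
\ker d\Xi(\zeta_0)=Y_q\times\{0\}\times\fm .
\end{equation}
This space has codimension $N-k+1=\dim E_{1/2}$, so $d\Xi(\zeta_0)$ is onto.

Now take $\zeta_0=(p,0)$ and $\dot\zeta=(0,0,\dot\Omega)$ with $\dot\Omega\neq0$. Then $\partial U$ converges on compact sets to a nonzero rotation mode, so it is not in $\cT_0$. By \eqref{eq:criterion}, $d\Psi(p,0)$ is injective on $\fm$. Choose a linear map $\lambda:E_0\to\fm$ such that $\lambda\circ d\Psi(p,0)$ is the identity on $\fm$.

The map $(\Xi,\lambda\Psi)$ is then a submersion at $(p,0)$. Its kernel there has dimension $k$ and meets $\fm$ only in $0$. So near $(p,0)$ its zero set is a smooth $k$-manifold, which projects diffeomorphically onto a submanifold $S\subset\R^N\times\R$. In other words, the zero set is the graph of a smooth map $\widehat\Omega:S\to\fm$.

After shrinking $\mathcal O$, this graph contains $\cZ$. Thus $Z\subset S$ and $\Gamma_q=e^{\widehat\Omega(q)}\Gamma$ for $q\in Z$. Finally, \eqref{eq:kernel} gives $T_qS\subset Y_q\times\{0\}$ for $q\in Z$, and both spaces have dimension $k$.
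\end{proof}

\appendix

\section{Proofs of the linear estimates}\label{s:app}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Translate time so that the interval is $[0,1]$. Let $\mathcal P=\partial_t-a^{il}\nabla_{il}+\frac12y\cdot\nabla_y$. Absorbing the first order term by ellipticity gives
\[
\mathcal P|v|^2\le C\yy|v|^2+|f|^2 .
\]
Since $a\le2$, for $0<c<\frac18$ we have
\[
\mathcal Pe^{c|y|^2}\ge\big(c(1-8c)|y|^2-C\big)e^{c|y|^2}.
\]
So $e^{C_ct+c|y|^2}$ is a supersolution of $\mathcal P-C\yy-1$ when $C_c$ is large. The first assertion follows from the maximum principle with $c=2\kappa$. To control spatial infinity, add an arbitrarily small multiple of the barrier with $c=\frac1{10}$.

For any $m$, the functions $e^{-mt+2\kappa|y|^2}$, $e^{2\kappa|y|^2}$ and $e^{\kappa|y|^2}$ are supersolutions outside a compact set. On that set we use the first assertion. This gives
\begin{equation}\label{eq:tail}
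e^{-2\kappa|y|^2}|v(1)|^2\le e^{-m}\|v(0)\|_\kappa^2+E^2+C_m(\|v(0)\|_\kappa+E)^2e^{-\kappa|y|^2}.
\end{equation}
With interior estimates, \eqref{eq:tail} shows that $e^L$ is compact.

Suppose that the second assertion fails for some $\eta$. Then there are counterexamples $v_i$ with $\delta=1/i$ and $C_\eta=i$, normalised by $\|v_i(0)\|_\kappa+E_i=1$. The first assertion forces $E_i\to0$. By interior estimates, a subsequence of $v_i-e^{tL}v_i(0)$ converges locally uniformly for $t>0$. The coefficients converge in $C^2_{\rm loc}$, so the limit is a distributional solution of $v_t=Lv$ with zero initial value. It is bounded by $Ce^{\kappa|y|^2}$, so pairing with the eigenfunctions shows that it is zero. By \eqref{eq:tail}, the convergence at $t=1$ holds in the norm $\|\cdot\|_\kappa$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dich}]
Let $\mathsf A$ be the left side of the asserted inequality, and let $\mathsf B$ be the expression in parentheses. Since $E_\beta$ is finite-dimensional, $\|\xi\|_{\kappa,3}\le C(\mathsf A+\mathsf B)\mu(t_1)$. Schauder estimates, up to the initial time, therefore give
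\[
e^{-\kappa|y|^2}\big(|v|+|\nabla v|+|\nabla^2v|\big)\le Ct^C(\mathsf A+\mathsf B)\mu(t)\qquad\text{on }|y|\le t .
\]
For $\sigma\in G$ we have
\[
(\partial_t-\cA)(v-\sigma v)=f-\sigma f+(\cA-\sigma\cA\sigma^{-1})\sigma v .
\]
By almost symmetry, the right side has norm at most $e^{-\gamma t}\mu(t)(C\mathsf B+o(1)\mathsf A)$, where $o(1)\to0$ as $t_*\to\infty$.

Put $w_i=\bar v(i)+e^{\gamma i}\tilde v(i)$. Let $\mathsf T$ act as $e^L$ on symmetric functions and as $e^{\gamma+L}$ on mean zero functions. Apply Lemma \ref{lem:step} to $v$ and to each $v-\sigma v$, and average over $\sigma$. Given $\eta$, for small $\delta$ and large $t_*$ we obtain
\[
\|w_{i+1}-\mathsf Tw_i\|_\kappa\le(C\eta\mathsf A+C_\eta\mathsf B)\mu(i),\qquad\mathsf A\le C\sup_i\frac{\|w_i\|_\kappa}{\mu(i)}+C\mathsf B .
\]
The eigenvalues of $\mathsf T$ on $E_\beta$ are at least $e^{\beta+\gamma}$, and its spectral radius on $\ker\Pi_\beta$ is at most $e^\beta$. Sum $\Pi_\beta w_i$ backwards from $t_2$, and sum $(1-\Pi_\beta)w_i$ forwards from $t_1$, where it depends only on $v_0$. Since $I$ is a compact subset of $(\beta,\beta+\gamma)$, both sums are dominated by geometric series. Thus $\mathsf A\le C\eta\mathsf A+C_\eta\mathsf B$, with $C$ independent of $\eta$. Choosing $\eta$ small finishes the proof.
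\end{proof}

\end{document}
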